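\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\sref}[1]{\S~\ref{#1}}

\begin{document}

\title{The first finite-size correction for\\
minimum matchings in random networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of the complete graph on $n$ vertices independent
exponential weights of mean~$1$.  The expected weight of the minimum
perfect matching tends to $\pi^2/12$.  In 1987 M\'ezard and Parisi used
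the replica method to predict a correction of order $1/n$, whose
coefficient, as amended by Parisi and Rati\'eville, is a series over odd
cycles.  W\"astlund proved that the correction lies between $0$ and
$(\log n)/n$.  We prove the prediction: the expected weight is
$\pi^2/12+\kappa/n+o(1/n)$, where $\kappa$ is an explicit series with one
positive term for each odd cycle length.  We also find the corresponding
term for matchings that cover any given fraction of the vertices.  The
proof expresses the correction in terms of odd alternating cycles through
uncovered vertices.  To control these cycles we slice the optimal basis of
the fractional problem into paths and splice the paths together with
independent edges, following a construction of Angel, Flaxman and Wilson
for spanning trees.
\end{abstract}

\section{Introduction}

We study the minimum matching of a complete graph with random edge
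weights, and determine its expected weight to order $1/n$.  For the
complete bipartite graph the expectation is given by an exact formula.  The
complete graph has odd cycles, and no exact formula is known.  Odd cycles
do not affect the limit, but they account for the whole of the next term,
and every odd length contributes to it.

\subsection{Definitions}

A \emph{$k$-matching} is a set of $k$ disjoint edges, and its weight is the
sum of the weights of these edges.  We write $m(n,k)$ for the expected
weight of the lightest $k$-matching of $K_n$ when the edge weights are
independent $\Exp(1)$ random variables.  Throughout,
\[
 j=n-2k
\]
is the number of vertices left uncovered.  We put $x^+=\max(x,0)$ and
$\Har_n=1+\frac12+\dots+\frac1n$.  For odd $\ell$ and $0<T\le\infty$ let
\[
 \kappa_\ell(T)=\frac1{2\ell}\int_{\max_i y_i\le T}
 \Big(\min_{1\le i\le\ell}(y_{i-1}+y_i)\Big)^+
 \prod_{i=1}^{\ell}\frac{dy_i}{1+e^{y_i}},
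 \qquad
 \kappa(T)=\sum_{\ell\text{ odd}}\kappa_\ell(T),
\]
where $y_0$ means $y_\ell$.  Finally $\kappa=\kappa(\infty)$.  The first
term of this series is $\kappa_1(\infty)=\pi^2/12$.

\subsection{Minimum matchings on random graphs}

M\'ezard and Parisi \cite{MP85} predicted that $m(n,n/2)\to\pi^2/12$, and
that the limit for $K_{n,n}$ is $\pi^2/6$.  Aldous \cite{Aldous} proved the
bipartite statement, by a method that also applies to $K_n$.  Much more is
now known in the bipartite case.  The expectation equals
$\sum_{i\le n}i^{-2}$ \cite{LW,NPS}, and recent work treats the moment
generating function \cite{W26} and the central limit theorem
\cite{Mordant}.

For $K_n$, M\'ezard and Parisi \cite{MP87} computed a correction of order
$1/n$ from the fluctuations around the replica saddle point.  Parisi and
Rati\'eville \cite{PR} corrected this calculation.  The coefficient
involves the traces of the odd powers of an integral operator, and these
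were later interpreted as contributions of odd cycles \cite{LPS,LMPS}.
These calculations are not rigorous.  The best rigorous estimate known to
us is due to W\"astlund \cite{W08}:
\[
 \frac{\pi^2}{12}<m(n,n/2)<\frac{\pi^2}{12}+\frac{\log n}{n}.
\]
It leaves even the order of the correction open.  We determine both the
order and the coefficient.

\begin{theorem}\label{main}
The constant $\kappa$ is finite, and as $n\to\infty$ through even values,
\[
 m(n,n/2)=\frac{\pi^2}{12}+\frac{\kappa}{n}+o\Big(\frac1n\Big).
\]
\end{theorem}

\begin{remark}
Let $A_g$ be the integral operator with kernel
$\mathbf 1_{y+y'\ge g}\,[(1+e^y)(1+e^{y'})]^{-1/2}$.  Then
$\kappa_\ell(\infty)=\frac1{2\ell}\int_0^\infty\operatorname{Tr}A_g^\ell\,dg$
for $\ell\ge3$.  Up to normalization, this is the form in which the series
appears in the physics literature.
\end{remark}

Theorem~\ref{main} is a special case of a result on $k$-matchings.  Let
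\begin{equation}\label{base}
 b(n,k)=\sum_{\substack{0\le i\le i'\\ i+i'<2k}}\frac1{(n-i)(n-i')}
 =\sum_{i=0}^{k-1}\frac{\Har_{n-i}-\Har_{j+i}}{n-i}.
\end{equation}

\begin{theorem}\label{partial}
If $j/n\to q\in[0,1)$, then
\[
 n\big(m(n,k)-b(n,k)\big)\to\frac{\kappa(\log(1/q))}{1+q}.
\]
\end{theorem}

\begin{remark}
W\"astlund showed that $b(n,k)$ is the expected value of the fractional
relaxation with loops (Theorem~\ref{WLP} below).  Thus
Theorem~\ref{partial} gives the asymptotics of the expected integrality
gap of that relaxation.
\end{remark}

\subsection{Proof strategy}

Removing one vertex at a time writes $m(n,k)-b(n,k)$ as a weighted sum of
error terms $\delta(\cdot,\cdot)$; this is done in \sref{prelim}.  In
\sref{collisions} we show that $\delta(n,k)$ is essentially $\E[\Phi_k]/j$,
where $\Phi_k$ counts the uncovered vertices that lie on a cheap odd
alternating cycle, which we call a flower.  The recursion, the bound in
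Lemma~\ref{step}, and the exposure process of \sref{collisions} are adapted
from W\"astlund \cite{W08,W10}.  They give $\E[\Phi_k]\le1$, and summing
$1/j$ produces the logarithm in his estimate.

When $j$ is of order $n$, the limit of $\E[\Phi_k]$ can be computed
locally, and this yields the series $\kappa$ (\sref{bulk}).  The main task
is to show that the range $j=o(n)$ contributes nothing.

For this we use the sliced-and-spliced construction of Angel, Flaxman and
Wilson \cite{AFW}.  They cut the minimum spanning tree into large pieces
and rejoin the pieces with independent edges, at a price that decreases as
the pieces grow.  In \sref{slice} we do the same to the optimal basis of
the fractional matching problem.  If the basis contained many long
alternating paths, we could slice them up and splice almost any selection
of the slices into alternating cycles at very little cost.  A small random
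change in the weights would then lower the optimum by more than is
possible.  It follows that nearly optimal matchings agree at almost all
vertices, with polynomial error bounds.  This is a quantitative relative of
the asymptotic essential uniqueness proved by Aldous \cite{Aldous}.  The
independent edges come from linear programming duality, as in
\cite{DFM,FS}, and the perturbation argument is in the spirit of Aizenman
and Wehr \cite{AW}.

We deduce that flowers are rare for $n^\alpha\le j=o(n)$ in \sref{middle},
and for $j\le n^\alpha$ in \sref{end}.  The pieces are added up in
\sref{sum}.  Apart from standard facts, we use without proof only
Theorems~\ref{WLP} and~\ref{WRS}, both due to W\"astlund.

\section{Adding and removing vertices}\label{prelim}

\subsection{The Poisson model}

We multiply all weights by $n$ and add some irrelevant edges.  Take a
Poisson process of rate $n/2$ on $(0,\infty)$, and for each of its points
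create an edge of that weight whose two ends are independent uniform
vertices.  Call the resulting multigraph $G=G_n$, and write $c_e$ for the
weight of~$e$.  Each pair of vertices receives edges at rate $1/n$, and
each vertex receives loops at rate $1/(2n)$.  Matchings never contain
loops.

We often use the Mecke formula \cite{LastPenrose}.  It says that the
expected number of edges between $s$ and $t$ with a given property equals
$\frac1n\int_0^\infty P(c)\,dc$, where $P(c)$ is the probability that a new
edge $st$ of weight $c$ has the property once it is added to~$G$.  The same
holds for tuples of edges.

Deleting a bounded number of specified vertices from $G$ gives a smaller
copy of the model, with weights scaled by $1+O(1/n)$.  We apply our
estimates to such graphs without further comment.

\subsection{Exchange properties}

Let $H$ be a graph in which different matchings have different weights.  We
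write $\mu_k(H)$ for its lightest $k$-matching, $M_k(H)$ for the weight of
this matching, and $U_k(H)$ for the set of vertices that it leaves
uncovered.  We omit the argument when it is $G$, so $\E[M_k]=n\,m(n,k)$.
Put $\theta_k(H)=M_k(H)-M_{k-1}(H)$, and for a vertex $s$ put
\[
 a_s(H,k)=M_k(H)-M_{k-1}(H-s),\qquad z_s(H,k)=M_k(H-s)-M_k(H),
\]
with $a_s(H,0)=0$.

\begin{lemma}\label{exchange}
The following hold whenever the matchings involved exist.
\begin{enumerate}
\item[(a)] $\mu_k(H)$ arises from $\mu_{k-1}(H)$ by one augmenting path.
In particular $U_k(H)\subset U_{k-1}(H)$.
\item[(b)] $\theta_k(H)\le\theta_k(H-s)\le\theta_{k+1}(H)$.
\item[(c)] $\mu_k(H-s)$ covers at most two vertices of $U_k(H)$.  Apart
from $s$, it misses at most one vertex covered by $\mu_k(H)$.
\item[(d)] The symmetric difference of $\mu_k(H)$ and $\mu_{k-1}(H-s)$
consists of a path starting at $s$ (possibly of length~$0$) and, only if
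this path has even length, one further path, which augments
$\mu_{k-1}(H-s)$.  In particular $\mu_{k-1}(H-s)$ covers at most one vertex
of $U_k(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the symmetric difference of two of these optimal matchings.  Its
components that avoid $s$ can be switched in both matchings.  If a nonempty
collection of them had equally many edges from each, then switching it
would make one of the two lighter.  So they are all augmenting paths for
the same matching.  A component containing $s$ begins with an edge of the
matching in $H$.  Counting edges now gives (a), (c) and (d).

Both for the pair $\mu_k(H-s),\mu_{k-1}(H)$ and for the pair
$\mu_{k+1}(H),\mu_{k-1}(H-s)$, some component avoids $s$ and augments the
smaller matching.  Switching it in both gives the two inequalities in (b).
\end{proof}

From the definitions and (b), $a_s(H,k)$ is nondecreasing in $k$, and
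\begin{equation}\label{az}
 0\le a_s(H,k)=\theta_k(H)-z_s(H,k-1)\le\theta_k(H),
 \qquad z_s(H,k)\le\theta_k(H-s).
\end{equation}
Also, no edge of $\mu_k(H)$ is heavier than $\theta_k(H)$.

Suppose that a new vertex $v$ is joined to each vertex of $H$ at rate
$1/n$.  Then $z_v(H+v,k)$ is the maximum of $(a_s(H,k)-c_{vs})^+$ over the
edges $vs$.  Hence
\begin{equation}\label{fresh}
 \Pr[v\in U_k(H+v)\mid H]=e^{-\Lambda_k(H)},
 \qquad\text{where }\Lambda_k(H)=\frac1n\sum_s a_s(H,k).
\end{equation}

\subsection{A recursion and some rough bounds}

Let $p(n,k)=\E[\Lambda_k]$ and
\[
 \delta(n,k)=p(n,k)-(\Har_n-\Har_j).
\]
By the definition of $a_s$ we have $m(n,k)=m(n-1,k-1)+p(n,k)/n$.
Iterating and comparing with \eqref{base} gives
\begin{equation}\label{recursion}
 n\big(m(n,k)-b(n,k)\big)=\sum_{i=0}^{k-1}\frac n{n-i}\,\delta(n-i,k-i).
\end{equation}
In the $i$th term there are $j+i$ uncovered vertices.

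\begin{lemma}\label{step}
We have $p(n,k)-p(n,k-1)\le2/(j+1)$.  Consequently
$\delta(n,k)\le1/(j+1)$.
\end{lemma}

\begin{proof}
Suppose $a_s(G,k-1)<c<a_s(G,k)$, and attach a pendant edge of weight $c$
at~$s$.  The best $(k-1)$-matching does not use it and the best
$k$-matching does.  The latter covers one vertex of $U_{k-1}$.  Let $v$ be
any of the other $j+1$ vertices of $U_{k-1}$, and move the free end of the
pendant edge to~$v$.  This creates no new matchings and preserves both
optima.  So the new edge covers $v$ in the best $k$-matching, while the
best $(k-1)$-matching misses~$v$.

Every graph has exactly two pairs (vertex, edge) of this kind.  The Mecke
formula therefore gives $2\ge(j+1)\E[\Lambda_k-\Lambda_{k-1}]$.  Summing,
$\delta(n,k)\le\sum_{i\ge j+2}\big(\frac1{i-1}-\frac1i\big)$.
\end{proof}

From now on we write $\lambda=\log(en/(j+1))$.

\begin{lemma}\label{theta}
We have $\E[\theta_k]=O(\lambda)$ and
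$\Pr[\theta_k>\log^3n]=O(n^{-10})$.  For every event $\mathcal E$,
$\E[\theta_k;\mathcal E]\le\Pr[\mathcal E]\log^3n+O(n^{-3})$.
\end{lemma}

\begin{proof}
The recursion and Lemma~\ref{step} give
$\E[\theta_k]\le\sum_{i<k}\frac n{n-i}\cdot\frac2{j+i+1}=O(\lambda)$.

Consider the edges of weight at most $C\log n$, for a large constant~$C$.
By a union bound, with probability $1-O(n^{-10})$ every set of
$r\le n/1000$ vertices has at least $100r$ neighbors along these edges, and
any two disjoint sets of size at least $n/1000$ are joined by one of them.

Assume this, and grow disjoint alternating trees from two vertices of
$U_{k-1}$.  When the last layer of each tree has $r\le n/1000$ vertices,
the trees have at most $8r$ vertices together, so each last layer has at
least $92r$ new neighbors.  Either one of these is uncovered, or we can add
$2r$ edges of $\mu_{k-1}$ to each tree.  Once $r>n/1000$, the two last
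layers are adjacent.  In every case we obtain an augmenting path with
$O(\log n)$ edges, so $\theta_k=O(\log^2n)$.

The last claim follows by Cauchy--Schwarz, since $\theta_k$ is at most the
weight of a fixed $k$-matching, which has second moment $O(n^4)$.
\end{proof}

\section{Collisions and flowers}\label{collisions}

\subsection{The exposure process}

For a set $A$ of \emph{exposed} vertices, form $G^A$ from $G$ by moving
each edge-end that lies outside $A$ to a private new vertex.  We call these
ends \emph{hidden}.  Every matching of $G$ is a matching of $G^A$, and
enlarging $A$ can only remove matchings.

We start with $A=\emptyset$ and go through \emph{levels} $r=1,2,\dots$.  A
\emph{round} at level $r$ finds $\mu_r(G^A)$ and exposes the true positions
of its hidden ends.  If two hidden ends lie at the same vertex, the round
is a \emph{collision}, and we play another round at the same level.
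Otherwise we have found $\mu_r(G)$, and we go to the next level.

During level $r$, the matching $\mu_{r-1}(G)$ has no hidden ends and is
optimal in $G^A$.  By Lemma~\ref{exchange}(a), each round therefore
involves at most two hidden ends.  Given what has been revealed so far, the
hidden ends are independent and uniform on the unexposed vertices.  Thus a
round that starts with $\nu\ge1$ unexposed vertices is a collision with
probability at most $1/\nu$.  Since $\nu$ decreases in every round that
involves a hidden end, we obtain the following.
\begin{equation}\label{dominate}
\parbox{0.85\textwidth}{The number of collisions in rounds with
$\nu_1\le\nu\le\nu_2$ is stochastically dominated by a sum of independent
Bernoulli variables with means $1/\nu_1,\dots,1/\nu_2$.}
\end{equation}

Let $\Phi_k$ be the number of vertices of $U_k$ that are exposed at the end
of level~$k$.  All of them were exposed by collisions.  Let $\mathcal B$ be
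the event that every vertex is exposed before the last round of level~$k$.
On $\mathcal B$, every vertex of $U_{k-1}$ was exposed by a collision.

\begin{lemma}\label{identity}
$0\le\delta(n,k)-\E[\Har_j-\Har_{j-\Phi_k}]\le\E[1+\theta_k;\mathcal B]$.
\end{lemma}

\begin{proof}
Describe a pendant edge by its base $s$ and its weight $c$.  Give these
pairs $1/n$ times the product of counting measure and Lebesgue measure.
Say that $(s,c)$ is \emph{taken} at round $i$ if this is the first round in
which adding the pendant edge would lower the optimum.

Suppose that $(s,c)$ is taken at level $r\le k$.  By
Lemma~\ref{exchange}(a), the improved matching has at most one hidden end
besides the free end of the pendant edge.  So it is a matching of $G$ plus
that edge, and $c<a_s(G,r)\le a_s(G,k)$.  Conversely, if $c<a_s(G,k)$ then
$(s,c)$ is taken no later than the last round of level~$k$.  Hence the
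pairs taken by the end of level $k$ have measure $\Lambda_k$.

Let round $i$ start with $\nu_i$ unexposed vertices and involve $h_i$
hidden ends.  Add to $G$ an edge $vs$ of weight $c$, where $v=s$ is
allowed.  Its end at $v$ is one of the hidden ends involved in round $i$ if
and only if, in the process on $G$, the pair $(s,c)$ is taken at round $i$
and $v$ is unexposed at the start of that round.  There are $\nu_i$ choices
of $v$.  By the Mecke formula, $\E[h_i/\nu_i;\nu_i\ge1]$ is therefore the
expected measure of the pairs taken at round $i$ on the event $\nu_i\ge1$.
(Loops have half the rate of other edges, but have two ends at $v$.)
Rounds with $\nu_i=0$ occur only on $\mathcal B$, and account for measure
at most $\Lambda_k\le\theta_k$.

Given the past, the expected value of $\Har_{\nu_i}-\Har_{\nu_{i+1}}$ is
$h_i/\nu_i$.  This is clear for $h_i\le1$.  For $h_i=2$ and $\nu_i\ge2$ it
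is the identity $\frac1\nu+(1-\frac1\nu)\frac1{\nu-1}=\frac2\nu$.  The one
exception is $h_i=2$, $\nu_i=1$, where the decrease is $1$ instead of~$2$.
This happens at most once, and only on $\mathcal B$.  Now sum over the
rounds, noting that $\nu$ goes from $n$ to $j-\Phi_k$.
\end{proof}

\begin{corollary}\label{phi}
We have $\delta(n,k)\ge0$.  For fixed $\alpha>0$ and $j\ge n^\alpha$,
\[
 \E[\Phi_k^2]=O(\lambda^2),\qquad
 \delta(n,k)=\frac{\E[\Phi_k]}j+O\Big(\frac{\lambda^2}{j^2}\Big).
\]
\end{corollary}

\begin{proof}
Only $n-j$ vertices are covered by $\mu_k$, so there are at least
$\min(\Phi_k,j/2)$ collisions in rounds with $\nu>j/2$.  By
\eqref{dominate}, $\min(\Phi_k,j/2)$ has second moment $O(\lambda^2)$, and
$\Pr[\Phi_k>j/2]$ decays faster than any power of~$n$.  If $\Phi_k\le j/2$,
then $\mathcal B$ fails and
$\Har_j-\Har_{j-\Phi_k}=\Phi_k/j+O(\Phi_k^2/j^2)$.  Now apply
Lemmas~\ref{identity} and~\ref{theta}.
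\end{proof}

\subsection{Flowers}

Let $w\in U_r$.  A \emph{$\mu_r$-flower at $w$} is an odd cycle through $w$
whose other vertices are matched along the cycle by $\mu_r$.  A loop at $w$
is a flower of length~$1$.  The \emph{cost} of a flower is the weight of
its edges outside $\mu_r$ minus the weight of its edges in $\mu_r$.
Removing an edge outside $\mu_r$ leaves two even alternating paths from
$w$, and each has nonnegative cost because $\mu_r$ is optimal.  So the
weight of that edge is at most the cost of the flower.

\begin{lemma}\label{flower}
A vertex $w\in U_{k-1}$ is exposed by a collision at some level $r\le k$ if
and only if there is a $\mu_{k-1}$-flower at $w$ of cost less than
$\theta_k$.
\end{lemma}

\begin{proof}
Suppose there is such a flower.  As long as $w$ is unexposed we have
$M_k(G^A)<M_k$, so $w$ is exposed before the last round of level~$k$.
Earlier rounds that are not collisions expose no vertex of $U_{k-1}$.

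Conversely, suppose there is a collision at $w$ at level~$r$.  The matching
found in that round is lighter than $M_r$.  If its two hidden ends belong
to a loop, then the loop is lighter than $\theta_r\le\theta_k$, and we are
done.

Otherwise let $ws$ be one of its two edges at $w$.  Add to $G$ a pendant
copy $w's$ of this edge, made very slightly heavier to avoid ties.  Then
$\mu_r(G+w')$ covers $w'$.  Hence so does $\mu_k(G+w')$, which is therefore
lighter than $M_k$.  Compare it with $\mu_{k-1}$ using
Lemma~\ref{exchange}(d), and let $P$ be the path starting at $w'$.  If $P$
does not end at $w$, then replacing $w'$ by $w$ turns it into an
alternating path in~$G$.  If $P$ is odd, it then costs at least $\theta_k$.
If $P$ is even, it costs at least $0$ and the further path costs at least
$\theta_k$.  Both cases contradict $M_k(G+w')<M_k$.  So $P$ ends at $w$,
and it is the required flower.
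\end{proof}

\section{Sliced-and-spliced matchings}\label{slice}

In this section we prove that a large family of nearly optimal matchings
can disagree at only a small fraction of the vertices.  We have not tried
to optimize the exponents.

\begin{theorem}\label{stable}
Let $\rho=((j+1)/n)^{1/110}$.  With probability $1-O(\sqrt\rho)$ the
following holds.  Let $\mathcal N$ be any family of at most $(j+1)/\rho$
$k$-matchings, each of which has weight at most $M_k+1/\rho$ and misses at
most two vertices covered by $\mu_k$.  Then all but $O(\rho n)$ vertices
have the same partner, or no partner, in $\mu_k$ and in every member of
$\mathcal N$.
\end{theorem}

We may assume that $\rho$ is small, and we ignore the rounding of large
parameters to integers.  Note that $n\ge\rho^{-110}$.

\subsection{The fractional problem}

Discard the loops, and keep only the lightest edge between each pair of
vertices.  Let $\LP_k$ be the minimum of $\sum_e c_ex_e$ subject to
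\[
 \sum_{e\ni v}x_e+y_v=1\quad\text{for all }v,\qquad
 \sum_ex_e=k,\qquad x,y\ge0.
\]

\begin{theorem}[W\"astlund \cite{W10}]\label{WLP}
If the loops of $G$ are also allowed, each counting twice in the constraint
at its vertex, then the expected value of this linear program is
$n\,b(n,k)$.
\end{theorem}

Loops can only lower the value.  So \eqref{recursion} and Lemma~\ref{step}
give
\begin{equation}\label{gap}
 \E[M_k-\LP_k]=O(\lambda).
\end{equation}

Resolve degeneracy by a fixed lexicographic perturbation of the right-hand
side.  Almost surely there is then exactly one optimal basis, and we let
$x$ denote its solution.  The basis and the weights of its edges determine
potentials $u_v$ such that the reduced weight
\[
 \bar c_{vw}=c_{vw}-u_v-u_w
\]
is zero on basic edges and nonnegative on the others.  (Each $u_v$ includes
half of the multiplier of the constraint $\sum x_e=k$.)  The weight of a
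$k$-matching is at least $\LP_k$ plus the sum of its reduced weights.

Given the basis and its weights, the only information about a nonbasic edge
is that its reduced weight is nonnegative.  So the nonbasic reduced weights
are conditionally independent, and
\begin{equation}\label{memoryless}
 \bar c_{vw}=(-u_v-u_w)^++(\text{an exponential of mean }n).
\end{equation}

A \emph{tight path} with $\ell$ \emph{links} is a path
$v_1v_1'v_2v_2'\cdots v_\ell v_\ell'$ of basic edges in which each link
$v_iv_i'$ has $x$-value at least $1/2$.  Note that
$u_{v_i}+u_{v_i'}\ge0$.  We use the parameters
\[
 D=\rho^{-2},\qquad\eta=\rho^6,\qquad B=D/\eta=\rho^{-8},\qquad
 h=\rho^{-42},\qquad \ell=4Bh.
\]

\subsection{Slicing and splicing}

\begin{lemma}\label{tight}
With probability $1-O(\rho)$, every family of vertex-disjoint tight paths
with $\ell$ links each has fewer than $6\rho n$ links in total.
\end{lemma}

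\begin{proof}
Call $v$ \emph{high} if $u_v>D/2$.  No edge of weight at most $D$ joins two
high vertices.  By a union bound, with probability $1-e^{-\Omega(n)}$ there
are at most $\rho n$ high vertices.  Call the weighted basis \emph{bad} if
it has at most $\rho n$ high vertices and contains a family as in the
statement with at least $6\rho n$ links.  We must show that
$\Pr[\text{bad}]=O(\rho)$.

Let $\sigma=4\eta/\sqrt h$, let the $\xi_e$ be independent uniform signs,
and let $\LP_k'$ be the optimum for the weights $c_e+\sigma\xi_e$.  As a
function $f$ of a single weight, the optimum is concave with slope in
$[0,1]$.  Therefore
\[
 \int_{\mathbb R}\Big(f(c)-\frac{f(c+\sigma)+f(c-\sigma)}2\Big)\,dc
 \le\frac{\sigma^2}2,
\]
and the integrand is nonnegative.  Each $c_e$ has density at most $1/n$, so
perturbing the weights one at a time gives
\begin{equation}\label{smooth}
 \E[\LP_k-\LP_k']\le\sigma^2n/4=4\eta^2n/h.
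\end{equation}
Given any weighted basis, the conditional expectation of $\LP_k-\LP_k'$ is
nonnegative, because $x$ remains feasible and the signs have mean zero.  We
show that for a bad basis it is $\Omega(\eta\rho^5n/h)$.  Together with
\eqref{smooth}, this gives $\Pr[\text{bad}]=O(\eta/\rho^5)=O(\rho)$.

\paragraph{Slicing.}
Cut each path of the family into $4B$ blocks of $h$ links.  Divide
$[-D/2,D/2]$ into $B$ intervals of length $\eta$.  The \emph{class} of a
block is the interval that contains the median of its values $u_{v_i}$.  A
block with no class contains at least $h/2$ high vertices, so there are at
most $2\rho n/h$ such blocks.

Walk along each path.  If the current block has no class, skip it.
Otherwise form a \emph{slice} running from this block to the last block of
the same class on the path, and resume after the slice.  Each class is used
at most once on a path, so at most half of the blocks are the first or last
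block of a slice.  Call the other blocks of a slice \emph{interior}.  There
are at least $3\rho n/h-2\rho n/h=\rho n/h$ interior blocks in total.  We
discard the slices that have none.

Consider a slice whose class has endpoints $\beta$ and $\beta+\eta$.  Its
first block has at least $h/2$ vertices $v_i$ with $u_{v_i}\ge\beta$, which
we call \emph{entrances}.  Its last block has at least $h/2$ vertices
$v_i'$ with $u_{v_i'}\ge-\beta-\eta$, which we call \emph{exits}.

\paragraph{Splicing.}
For distinct slices $S,S'$ of the same class, draw an arc $S\to S'$ if some
edge from an exit of $S$ to an entrance of $S'$ has reduced weight at most
$2\eta$.  By \eqref{memoryless} the arcs are independent, and each is
absent with probability at most $\exp(-h^2\eta/4n)$.  Let
$d=4n/(h^{3/2}\eta^{1/2})=4\rho^{18}n/h$.  There are at most $n/h$ slices.
So, except with probability
\[
 B\,4^{n/h}\exp(-d^2h^2\eta/4n)\le Be^{-2n/h},
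\]
there is an arc from any set of $d$ slices to any disjoint set of $d$
slices of the same class.

When this holds, any set of slices of one class contains a directed cycle
through all but at most $4d$ of its members.  Indeed, depth-first search
finds a path missing at most $2d$ members, and there is an arc from the
last $d$ members of the path to the first~$d$ (see \cite{BKS}).

Such a cycle gives an alternating cycle in $G$, which crosses each of its
slices from an entrance to an exit.  We lower $x$ by $1/2$ on its links and
raise $x$ by $1/2$ on its other edges.  The result is feasible.  In the
unperturbed weights, the change costs at most $\eta$ for each slice used.

\paragraph{Selecting the slices.}
For a slice with $b$ interior blocks, consider the $2hb-1$ path edges with
both ends in these blocks.  Call the slice \emph{favorable} if the sum of
$\xi_e$ over the links among them exceeds the sum over the others by at
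least $\sqrt{hb}$.  The probability of this is bounded below by a positive
constant.  We splice the favorable slices of each class, and the resulting
cycles are disjoint.

Each slice that is used saves at least
$\frac\sigma2\sqrt{hb}-\eta\ge\eta\sqrt b$.  The remaining signs on the
cycles played no part in the selection, so they contribute zero on average.
Since $b\le4B$, the sum of $\sqrt b$ over all slices is at least
$\rho n/(h\sqrt{4B})=\rho^5n/(2h)$.  The favorable slices that the cycles
miss contribute at most $4dB\sqrt{4B}=O(\rho^6n/h)$ to this sum.  Hence the
expected saving is $\Omega(\eta\rho^5n/h)$, as claimed.
\end{proof}

\subsection{Agreement of nearly optimal matchings}

\begin{proof}[Proof of Theorem~\ref{stable}]
By \eqref{gap}, \eqref{memoryless} and Markov's inequality, with
probability $1-O(\sqrt\rho)$ we have $M_k-\LP_k\le1/\rho$, at most
$\rho^{54}n$ nonbasic edges have reduced weight below $\rho^{55}$, and the
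conclusion of Lemma~\ref{tight} holds.  Assume all this, and add $\mu_k$ to
$\mathcal N$.

The reduced weights of all members of $\mathcal N$ sum to
$O((j+1)/\rho^2)=O(\rho^{108}n)$.  So the members use $O(\rho^{53}n)$
different nonbasic edges.  Call a vertex \emph{irregular} if it lies on one
of these edges or is missed by some member.  The number $I$ of irregular
vertices is $O(\rho^{53}n)$.

Let $F$ be the set of basic variables on which the fractional optimum and
the members of $\mathcal N$ do not all agree.  Regard $F$ as a graph, in
which a slack variable $y_v$ is a half-edge at $v$.  Let $V$ be the set of
vertices that it meets, and let $S$ be its number of half-edges.  A vertex
at which the members disagree is irregular or lies in $V$, so it suffices
to bound $|V|$.

Basic columns are linearly independent, so $|F|\le|V|+1$, and hence
\[
 \sum_{v\in V}(\deg_Fv-2)\le2-S.
\]
By the constraint at $v$, a vertex $v\in V$ that is not irregular has
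degree at least~$2$.  Therefore $S+\sum_v(\deg_Fv-2)^+\le I+2$.  Call a
vertex of $V$ \emph{special} if it is irregular, has degree at least $3$,
or carries a half-edge.  The special vertices have total degree $O(I+1)$.

Every other vertex of $V$ meets exactly two edges of $F$.  The remaining
variables at such a vertex have common integer values, and these must be
zero.  So the two edges have values summing to $1$, in $x$ and in every
member.  No cycle of $F$ avoids the special vertices: an odd one is
impossible for a matching, and an even one would be linearly dependent.

Thus the nonspecial vertices form $O(I+1)$ disjoint paths, on each of which
every second edge has $x$-value at least $1/2$.  Cut these into tight paths
with $\ell$ links, leaving $O(\ell)$ vertices over from each.  By
Lemma~\ref{tight}, $|V|\le12\rho n+O(\ell(I+1))=O(\rho n)$.
\end{proof}

\section{Linearly many uncovered vertices}\label{bulk}

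\subsection{The local limit}

Fix $T>0$, and put $q=e^{-T}$ and $\theta=2T/(1+q)$.  Let $W(H)$ be the
maximum of $\sum_e(\theta-c_e)$ over all matchings of $H$.  In $G$ it is
attained by $\mu_{k(\theta)}$, where $k(\theta)$ is the number of $k$ with
$\theta_k<\theta$.  The optimal matchings of $H$ and $H-s$ differ by one
path starting at~$s$.  The quantity $X_s(H)=\theta/2-W(H)+W(H-s)$ lies in
$[-\theta/2,\theta/2]$ and satisfies
\begin{equation}\label{cavity}
 X_s(H)=\min\Big(\theta/2,\ \min_{st}\big(c_{st}-X_t(H-s)\big)\Big).
\end{equation}

\begin{theorem}[W\"astlund \cite{W12}]\label{WRS}
Consider the Galton--Watson tree in which the weights of the edges from a
vertex to its children form a Poisson process of rate $1$ on $[0,\theta]$.
Start the recursion \eqref{cavity} from arbitrary values in
$[-\theta/2,\theta/2]$ at depth $d$.  As $d\to\infty$, the value at the
root converges almost surely, uniformly in the starting values.  The limit
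$X$ satisfies
\[
 \Pr[X\ge x]=\frac{1+q}{1+e^{(1+q)x}}\qquad\text{for }|x|\le\theta/2.
\]
\end{theorem}

Along edges lighter than $\theta$, the neighborhoods of fixed vertices
$v_0,\dots,v_{\ell-1}$ of $G$ converge to independent copies of this tree.
So there is a coupling with independent copies $X_i$ of $X$ under which,
for every set $I$ of indices,
\begin{equation}\label{additive}
 W(G)-W(G-\{v_i:i\in I\})\to\sum_{i\in I}(\theta/2-X_i)
\end{equation}
in probability.  The inner minimum in \eqref{cavity} has no atom at
$\theta/2$.  So with probability tending to $1$, the vertex $v_0$ is
uncovered exactly when $X_0=\theta/2$, whichever of the other $v_i$ are
deleted.  By a second moment argument, the optimum leaves $(q+o(1))n$
vertices uncovered with high probability.

\subsection{Counting flowers}

Call a $\mu_{k(\theta)}$-flower \emph{cheap} if its cost is less than
$\theta$.  Let $\Phi^\theta$ be the number of vertices of $U_{k(\theta)}$
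with a cheap flower, and let $\Phi^\theta_L$ be the number with one of
length at most $L$.  For odd $\ell$ define
\[
 \varphi_\ell(T)=\frac1{2(1+e^T)}\int_{(-\infty,T]^{\ell-1}}
 \Big(\min_{1\le i\le\ell}(y_{i-1}+y_i)\Big)^+
 \prod_{i=1}^{\ell-1}\frac{dy_i}{1+e^{y_i}},\qquad y_0=y_\ell=T,
\]
and let $\varphi=\sum_{\ell\text{ odd}}\varphi_\ell$.  Singling out the
largest coordinate in the definition of $\kappa_\ell$ shows that
\begin{equation}\label{kappa}
 \kappa(T)=\int_0^T\varphi(t)\,dt.
\end{equation}

\begin{lemma}\label{count}
As $n\to\infty$, we have
$\E[\Phi_L^\theta]\to\sum_{\ell\le L,\ \ell\text{ odd}}\varphi_\ell(T)$ and
$\E[\Phi^\theta]\to\varphi(T)<\infty$.
\end{lemma}

\begin{proof}
All edges of a cheap flower are lighter than $\theta$.  Two short cheap
flowers at one vertex form a bounded subgraph with more edges than
vertices, and the expected number of such subgraphs is $O(1/n)$.  So for
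the first claim we may count flowers instead of vertices.

Add to $G$ a cycle $v_0v_1\cdots v_\ell$, where $v_\ell=v_0$, with weights
$c_1,\dots,c_\ell\in[0,\theta]$.  By the Mecke formula, the expected number
of cheap flowers of length $\ell$ is $\frac12+o(1)$ times the integral over
these weights of the probability that the cycle is a cheap flower at $v_0$.
The factor $\frac12$ accounts for the two directions, or for the rate of
loops when $\ell=1$.  Define
\[
 g=\theta-(c_1-c_2+\dots+c_\ell),\qquad x_0=\theta/2,\qquad
 x_{i-1}+x_i=c_i+g.
\]
Then $x_\ell=\theta/2$, and the map
$(c_1,\dots,c_\ell)\mapsto(g,x_1,\dots,x_{\ell-1})$ preserves volume.

We need $g>0$, and we need the optimum to use the even edges of the cycle
and leave $v_0$ uncovered.  By \eqref{additive}, using the $i$th edge gains
$X_{i-1}+X_i-c_i$ in the limit.  So we need $X_0=\theta/2$, which has
probability $q$, and we need the even edges to form the best matching of
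the cycle for these gains.  Any other matching of the cycle is reached by
switching disjoint arcs, of the following three kinds.
\begin{itemize}
\item The first $i$ edges, with $i$ even.  This gains $x_i-X_i$.
\item The last $\ell-i$ edges, with $i$ odd.  This gains $x_i-X_i$.
\item The arc from $v_i$ to $v_{i'}$, with $i<i'$, $i$ odd and $i'$ even.
This gains $(x_i-X_i)+(x_{i'}-X_{i'})-g$.
\end{itemize}
The condition is thus that $X_i\ge x_i$ for $0<i<\ell$.  The constraints
$c_i\ge0$ say that $g\le\min_i(x_{i-1}+x_i)$.  Integrating over $g$, the
expected number of flowers tends to
\[
 \frac q2\int\Big(\min_i(x_{i-1}+x_i)\Big)^+
 \prod_{i=1}^{\ell-1}\Pr[X\ge x_i]\,dx_i.
\]
The integrand vanishes unless all $|x_i|\le\theta/2$, and the substitution
$y_i=(1+q)x_i$ turns this expression into $\varphi_\ell(T)$.

It remains to bound $\E[\Phi^\theta-\Phi_L^\theta]$.  Let $P_s$ be the path
by which the optima of $G$ and $G-s$ differ.  If $ws$ is an edge of a cheap
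flower at $w$ and $s\ne w$, then
\[
 W(G-s-w)\le W(G)-\theta+c_{ws}<W(G-s).
\]
So $P_s$ ends at $w$, and together with $ws$ it forms a cheap flower.  The
edge $ws$ does not affect $P_s$, and $P_s$ determines $w$.  The Mecke
formula gives $\E[\Phi^\theta-\Phi^\theta_L]\le\theta\Pr[|P_s|\ge L]$.  It
therefore suffices to show that $\E|P_s|$ is bounded.

A fixed vertex $v\ne s$ is the far end of $P_s$ with probability at most
$1/(n-1)$.  It is the far end if it has exactly one edge $vt$ lighter than
$\theta$, and $c_{vt}-\theta/2$ lies between $X_t(G-v)$ and $X_t(G-v-s)$.
Hence $\E|X_t(G-v)-X_t(G-v-s)|=O(e^\theta/n)$, and the same bound holds
with $G$ in place of $G-v$.  A new edge $vt$ is used in $G$ exactly when it
is lighter than $X_v(G)+X_t(G-v)$, and similarly in $G-s$.  One more use of
the Mecke formula gives $\E|P_s|=O(e^\theta)$.
\end{proof}

\subsection{Matchings of a given size}

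\begin{proposition}\label{P:bulk}
For all but countably many $T>0$, if $j/n\to e^{-T}$ then
$j\,\delta(n,k)\to\varphi(T)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{flower}, each vertex counted by $\Phi^\theta$ is exposed by a
collision no later than level $k(\theta)+1$.

In the other direction, $\Phi_{k(\theta)}\le\Phi^\theta$.  Indeed, let $w$
be counted by $\Phi_{k(\theta)}$, and suppose that it has no cheap loop.
By Lemma~\ref{flower}, adding a pendant copy $w's$ of a suitable edge $ws$
increases $W$.  The two optima differ by a path from $w'$.  This path ends
at $w$, since otherwise it could be used to improve the optimum of $G$.  So
it is a cheap flower.

Take $T'<T<T''$, with corresponding values $\theta'$ and $\theta''$.  With
high probability $k(\theta')<k<k(\theta'')$, and then
\[
 \Phi_k\le\Phi^{\theta'}+C',\qquad\Phi_L^{\theta''}\le\Phi_k+C'',
\]
where $C'$ counts the collisions at levels in $(k(\theta'),k]$ and $C''$
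counts those at levels in $(k,k(\theta'')+1]$.  By Corollary~\ref{phi},
with high probability $\nu/n$ stays within $o(1)$ of $[e^{-T},e^{-T'}]$ in
the first range of levels, and within $o(1)$ of $[e^{-T''},e^{-T}]$ in the
second.

The variables $\Phi_k$ and $\Phi_L^{\theta''}$ have bounded second moments,
the latter because it is at most $L$ times a count of short cycles.  So the
exceptional events are negligible.  Applying \eqref{dominate} and
Lemma~\ref{count}, and letting $L\to\infty$, we get
\[
 \varphi(T'')-(T''-T)\le\liminf\E[\Phi_k]\le\limsup\E[\Phi_k]
 \le\varphi(T')+(T-T').
\]
In particular $\varphi(t)-t$ is nonincreasing, so $\varphi$ has at most
countably many discontinuities.  At every other point
$\E[\Phi_k]\to\varphi(T)$, and Corollary~\ref{phi} finishes the proof.
\end{proof}

\section{Polynomially many uncovered vertices}\label{middle}

By Lemma~\ref{exchange}(d), $\mu_{k-1}(G-s)$ covers at most one vertex
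$w\in U_k$.  The price of doing without this vertex is
\[
 \gamma_s=z_w(G-s,k-1)=a_s(G,k)-a_s(G-w,k)\le a_s(G,k)\le\theta_k.
\]
If there is no such vertex we put $\gamma_s=0$.  We show that $\gamma_s$ is
usually small, and deduce that flowers are rare.  In this section $j\ge1$
and
\[
 r=\min(j,n/j),\qquad\tau=r^{1/2000},\qquad g=\tau^{-2}.
\]

Fix $s$, let $H=G-s$, and abbreviate $z_t(\cdot,k-1)$ to $z_t(\cdot)$.  For
$t\in H$, let $w(H,t)$ be the vertex other than $t$ that is covered by
$\mu_{k-1}(H)$ but not by $\mu_{k-1}(H-t)$, if there is one.  Writing
$w=w(H,t)$, call a vertex $t'\ne w$ \emph{attached} if
$z_{t'}(H)-z_{t'}(H-w)>g/2$.  Let $\pi(H,t)$ be $1/n$ times the number of
attached vertices, with $\pi(H,t)=0$ if $w$ does not exist.

\begin{lemma}\label{attached}
For fixed $t$ we have $\E[\pi(H,t)]=O(1/(gj))$.
\end{lemma}

\begin{proof}
We may assume that $j$ is large.  Whether $t'$ is attached is determined by
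the optimal $(k-1)$-matchings of $H$, $H-t$, $H-t'$, $H-w$ and $H-w-t'$.
By Lemma~\ref{exchange}(c), these together cover at most $8$ of the $j-1$
vertices of $U_k(H)$.  Deleting any other vertex $v\ne t,t'$ of $U_k(H)$
leaves them unchanged.  Thus
\begin{equation}\label{probe}
 (j-11)\,\pi(H,t)\le\sum_{v\in U_k(H)\setminus\{t\}}\pi(H-v,t).
\end{equation}

Now fix $v\ne t$, condition on $H'=H-v$, and let $w'=w(H',t)$.  By
\eqref{az} and Lemma~\ref{exchange}(b), each vertex $t'$ that is attached
in $H'$ satisfies
\[
 a_{t'}(H'-w',k)>a_{t'}(H',k)+g/2.
\]
The event $v\in U_k(H)$ says only that $v$ has no edges below the
thresholds $a_{t'}(H',k)$.  Given this event, $v$ is therefore covered by
$\mu_k(H-w')$ with probability at least
$1-e^{-g\pi(H',t)/2}\ge g\pi(H',t)/4$.

On the other hand, at most four vertices $v\in U_k(H)$ can be covered in
this way.  For all but two of them $w(H-v,t)=w(H,t)$, and
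$\mu_k(H-w(H,t))$ covers at most two vertices of $U_k(H)$.  So the right
side of \eqref{probe} has expectation at most $16/g$.
\end{proof}

\begin{lemma}\label{gamma}
$\E[\gamma_s;\theta_k\le\tau]=O(1/\tau)$.
\end{lemma}

\begin{proof}
Call $s$ \emph{unstable} if its partners in $\mu_k$ and $\mu_k(G-w)$ differ
for some $w$ with $z_w(G,k)\le1$.  As in \eqref{fresh},
\[
 \Pr[z_w(G,k)\le1\mid G-w]
 =\exp\Big(-\frac1n\sum_t(a_t(G-w,k)-1)^+\Big)
 \le e\Pr[w\in U_k\mid G-w].
\]
So the expected number of such $w$ is at most $ej$.  Apply
Theorem~\ref{stable} to the corresponding matchings $\mu_k(G-w)$.  By
Markov's inequality and symmetry,
\begin{equation}\label{unstable}
 \Pr[s\text{ is unstable}]=O(r^{-1/220})=O(\tau^{-7}).
\end{equation}

Give an edge $st$ the \emph{value} $c_{st}+z_t(H)$.  Given $H$, the
expected number of values below $y$ is
\[
 L(y)=\frac1n\sum_t(y-z_t(H))^+.
\]
Let $a$ be the least value, attained by the edge $st$.  Then $L(a)$ is an
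$\Exp(1)$ variable.

Suppose that $\gamma_s\ge g$ and $\theta_k\le\tau$.  Then $\mu_k$ covers
$s$, so it consists of $st$ and $\mu_{k-1}(H-t)$.  Hence
$a=a_s(G,k)\in[g,\tau]$, and the vertex in the definition of $\gamma_s$ is
$w=w(H,t)$.  We may assume that
\begin{equation}\label{assume}
 L(a)\ge g\qquad\text{and}\qquad\pi(H,t)\le g/(2\tau).
\end{equation}
Indeed, the first condition fails with probability at most $g$.  Since
$c_{st}\le\tau$, a union bound over the edges at $s$ and
Lemma~\ref{attached} show that the second fails with probability
$O(\tau^2/(g^2j))=O(\tau^{-2})$.

Add a new edge $e=st'$ with value in $(a-g/2,a)$, where $t'$ is not
attached.  Then $\mu_k(G+e)$ uses $e$.  Also $z_w(G+e,k)\le g/2$, because
$\mu_k(G)$ misses $w$.  Any $k$-matching that uses $e$ and misses $w$ has
weight at least
\[
 M_{k-1}(H-w)+c_e+z_{t'}(H-w)>M_{k-1}(H)+\gamma_s+a-g\ge M_k(G).
\]
So $\mu_k(G+e-w)$ does not use $e$, and $s$ is unstable in $G+e$.

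The function $L$ is convex with $L(0)=0$.  So by \eqref{assume} the total
intensity of such edges $e$ is at least
\[
 L(a)-L(a-g/2)-\frac g2\pi(H,t)
 \ge\frac{gL(a)}{2\tau}-\frac{g^2}{4\tau}\ge\frac1{4\tau^5}.
\]
In any graph at most one edge at $s$ belongs to $\mu_k$.  The Mecke formula
and \eqref{unstable} now give
\[
 \Pr[\gamma_s\ge g,\ \theta_k\le\tau]
 \le O(\tau^{-2})+4\tau^5\Pr[s\text{ is unstable}]=O(\tau^{-2}).
\]
The lemma follows because $\gamma_s\le\theta_k$.
\end{proof}

\begin{proposition}\label{P:middle}
For fixed $\alpha>0$ and $j\ge n^\alpha$, we have
$j\,\delta(n,k)=O(\lambda^2r^{-1/4000})$.
\end{proposition}

\begin{proof}
By Lemma~\ref{flower}, a vertex $w$ counted by $\Phi_k$ has a loop lighter
than $\theta_k$ or an edge $ws$ lighter than $a_s(G,k)$.  Suppose that such
an edge is added to $G$ and that $w$ is then uncovered.  In this case
$w\in U_k(G)$, the value $\theta_k$ is unchanged, and the weight of the
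edge lies between $a_s(G-w,k)$ and $a_s(G,k)$.  By the Mecke formula and
Lemma~\ref{gamma},
\[
 \E[\Phi_k;\theta_k\le\tau]\le\frac{j\tau}{2n}
 +\E[\gamma_s;\theta_k\le\tau]=O(1/\tau).
\]
By Cauchy--Schwarz, Corollary~\ref{phi} and Lemma~\ref{theta}, we have
$\E[\Phi_k;\theta_k>\tau]=O(\lambda\sqrt{\lambda/\tau})$.  Now apply
Corollary~\ref{phi}.
\end{proof}

\section{The last few uncovered vertices}\label{end}

For small $j$ we show that the two ends of a flower can be exchanged with
the two ends of the last augmenting path at almost no cost.  The exchange
takes place in the graph left after deleting some uncovered vertices.  This
graph is not distributed like $G$, so we first show that the deletion keeps
unlikely events unlikely.

\begin{lemma}\label{transfer}
For every $\eps\in(0,1)$ there is an $\eps'>0$ with the following property.
Let $\mathcal E$ be an isomorphism-invariant set of weighted graphs such
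that $\Pr[G-v\in\mathcal E]=O(n^{-\eps})$ for a fixed vertex $v$.  If
$1\le j\le n^{\eps'}$, then
\[
 \Pr[G-w\in\mathcal E\text{ for some }w\in U_k]=O(n^{-\eps'}).
\]
\end{lemma}

\begin{proof}
Choose $k'\le k$ with $J=n-2k'=n^{\eps/4}+O(1)$, and define $\gamma_s$ at
level $k'$.  Every $w\in U_k$ lies in $U_{k'}$, so
\[
 \Lambda_k(G-w)\ge\Lambda_{k'}(G-w)
 \ge\Lambda_{k'}(G)-\frac{\theta_{k'}}n-\frac1n\sum_s\gamma_s.
\]
By Lemmas~\ref{theta} and~\ref{gamma}, the subtracted terms total at most
$1$, except with probability $O(J^{-1/2000}\log n)$.  By \eqref{fresh} and
symmetry, $\E[e^{-\Lambda_{k'}(G)}]=(J+1)/(n+1)$.  So
$e^{-\Lambda_{k'}(G)}\le J^2/n$, except with probability $O(1/J)$.

Outside these two events, $e^{-\Lambda_k(G-w)}\le eJ^2/n$ for all
$w\in U_k$.  By \eqref{fresh}, the expected number of $w\in U_k$ that
satisfy this bound and have $G-w\in\mathcal E$ is
$O(J^2n^{-\eps})=O(n^{-\eps/2})$.
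\end{proof}

\begin{lemma}\label{four}
There is an $\eps>0$ with the following property.  Suppose
$2\le j\le\sqrt n$, and let $f(s,t)=M_k(G-s-t)$.  For fixed distinct
vertices $s,s',t,t'$, with probability $1-O(n^{-\eps})$ we have
\[
 |f(s,t')+f(s',t)-f(s,t)-f(s',t')|\le n^{-\eps}.
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{stable} in $G-t'$ to the two matchings
$\mu_k(G-t'-s)$ and $\mu_k(G-t'-s')$.  Their excess weights are bounded by
\eqref{az} and Lemma~\ref{theta}.  By symmetry, the probability that $t$ is
not covered by the same edge in both is $O(n^{-3\eps})$, for a suitable
absolute constant $\eps>0$.  The same holds with $t$ and $t'$ exchanged.

Let $v$ be a fifth vertex.  A new edge $tv$ enters the first of these
matchings if it is lighter than $c_1(v)$, and enters the second if it is
lighter than $c_2(v)$, where
\begin{align*}
 c_1(v)&=f(s,t')-M_{k-1}(G-s-t-t'-v),\\
 c_2(v)&=f(s',t')-M_{k-1}(G-s'-t-t'-v).
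\end{align*}
By the Mecke formula,
$\E\big[\frac1n\sum_v|c_1(v)^+-c_2(v)^+|\big]=O(n^{-3\eps})$.  So the set
$Q$ of those $v$ with $|c_1(v)^+-c_2(v)^+|\ge n^{-\eps}$ has expected size
$O(n^{1-2\eps})$.  This set is independent of the edges at $t'$.  Hence,
with probability $1-O(n^{-\eps})$, the vertex $t'$ has no edge of weight at
most $\log^3n$ to $Q$, and no edge at all of weight less than $n^{-\eps}$.

With probability $1-O(n^{-\eps})$, the matchings $\mu_k(G-t-s)$ and
$\mu_k(G-t-s')$ therefore cover $t'$ by the same edge $t'v$, with
$v\notin Q$ and with weight $c\ge n^{-\eps}$.  In that case
\[
 c_1(v)=f(s,t')-f(s,t)+c,\qquad c_2(v)=f(s',t')-f(s',t)+c.
\]
If $f(s,t')\ge f(s,t)$, then $c_1(v)\ge n^{-\eps}$, and $v\notin Q$ forces
$|c_1(v)-c_2(v)|<n^{-\eps}$.  This is the desired inequality.  The case
$f(s,t')<f(s,t)$ follows by exchanging $t$ and $t'$.
\end{proof}

\begin{proposition}\label{P:end}
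There is an $\alpha>0$ such that $\delta(n,k)=O(n^{-2\alpha})$ for
$0\le j\le n^\alpha$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{identity} and~\ref{theta}, it suffices to show that
$\Pr[\Phi_k\ge1\text{ or }\mathcal B]=O(n^{-3\alpha})$.

On either event, Lemma~\ref{flower} gives a vertex $w\in U_{k-1}$ with a
$\mu_{k-1}$-flower of cost less than $\theta_k$.  There is also a second
augmenting structure for $\mu_{k-1}$, of cost at most $\theta_k$, whose
ends $v,v'$ lie in $U_{k-1}\setminus\{w\}$.  If $\Phi_k\ge1$, we take
$w\in U_k$ and use the path leading from $\mu_{k-1}$ to $\mu_k$.  On
$\mathcal B$, we use a flower at another vertex $v=v'$.

For a graph $K$ on $n-2$ or $n-3$ vertices, put $f(s,t)=M_{k-2}(K-s-t)$.
Call a quadruple $(s_1,s_2,s_3,s_4)$ \emph{exceptional} if it has a
repeated entry or if
\[
 f(s_1,s_3)+f(s_2,s_4)>f(s_1,s_2)+f(s_3,s_4)+n^{-\eps}.
\]
Call $K$ \emph{good} if at most a fraction $n^{-\eps}$ of the quadruples
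are exceptional.  We use Lemma~\ref{four}, Markov's inequality, and two or
three applications of Lemma~\ref{transfer} at level $k-1$.  They show that
if $\eps>0$ is small enough and $j\le n^\eps$, then with probability
$1-O(n^{-\eps})$ every graph obtained from $G$ by deleting two or three
vertices of $U_{k-1}$ is good.

We may assume that $\theta_k\le\log^3n$.  Call an edge \emph{light} if its
weight is at most $\log^3n$.  Adding edges at vertices that are uncovered
afterwards does not change $\mu_{k-1}$.  So the Mecke formula shows that,
except with probability $O((j+2)^3n^{-\eps}\log^{12}n)$, neither of the
following exists:
\begin{itemize}
\item a light edge or loop with both ends in $U_{k-1}$;
\item distinct light edges $ws_1,ws_2,vs_3,v's_4$, with
$w,v,v'\in U_{k-1}$ and $w\notin\{v,v'\}$, such that $K=G-\{w,v,v'\}$ is
good and $(s_1,s_2,s_3,s_4)$ is an exceptional quadruple of $K$.
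\end{itemize}

Let the cheapest flower at $w$ have cost $\theta_k-\Delta$ and end edges
$ws_1,ws_2$.  Let the second structure have end edges $vs_3,v's_4$.  These
four edges are light, and we denote their weights by $c_1,\dots,c_4$.  With
$K=G-\{w,v,v'\}$ we have
\begin{align*}
 c_1+c_2+f(s_1,s_2)&\le M_k-\Delta,& c_1+c_3+f(s_1,s_3)&\ge M_k,\\
 c_3+c_4+f(s_3,s_4)&\le M_k,& c_2+c_4+f(s_2,s_4)&\ge M_k.
\end{align*}
The inequalities on the right hold because their left sides are weights of
$k$-matchings of $G$.  The quadruple is not exceptional, so
$0<\Delta\le n^{-\eps}$.

Such a near tie is unlikely.  One of the two end edges of the flower, say
$ws$, is not in $\mu_k$.  Removing it changes neither $\mu_{k-1}$ nor
$\mu_k$, and the rest of the flower is the cheapest even alternating path
from $w$ to $s$.  Given the other edges, $c_{ws}$ is thus confined to an
interval of length $n^{-\eps}$.  By the Mecke formula, the expected number
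of such edges is at most $(j+2)n^{-\eps}$.  So we may take
$\alpha=\eps/7$.
\end{proof}

\section{Summing the corrections}\label{sum}

\begin{proof}[Proof of Theorem~\ref{partial}]
Fix a small $\eps>0$, and split the sum \eqref{recursion} according to the
number $j+i$ of uncovered vertices.  Note that $n/2\le n-i\le n$.

By Proposition~\ref{P:end}, the terms with $j+i\le(n-i)^\alpha$ contribute
$O(n^{-\alpha})$.  By Proposition~\ref{P:middle}, the other terms with
$j+i\le\sqrt n$ contribute $o(1)$, and those with $\sqrt n<j+i\le\eps n$
contribute $O(\eps^{1/4000}\log^2(1/\eps))$.

In the remaining terms we write $i=\lfloor xn\rfloor$.  We have
$0\le(j+i)\,\delta(n-i,k-i)\le1$.  So by Proposition~\ref{P:bulk} and
bounded convergence, their sum tends to
\[
 \int_{(\eps-q)^+}^{(1-q)/2}
 \varphi\Big(\log\frac{1-x}{q+x}\Big)\frac{dx}{(1-x)(q+x)}.
\]
In particular the whole sum is bounded, and so this integral stays bounded
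as $\eps\to0$.  Let $\eps\to0$ and substitute $T=\log\frac{1-x}{q+x}$.  The
limit is $\frac1{1+q}\int_0^{\log(1/q)}\varphi(T)\,dT$, and \eqref{kappa}
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The case $q=0$ above shows that $\kappa<\infty$ and that
$m(n,n/2)=b(n,n/2)+\kappa/n+o(1/n)$.  Let $b_n$ be the sum of $1/(xy)$ over
the integers $1\le y\le x\le n$ with $x+y>n$, so that $b(n,n/2)=b_n$ for
even $n$.  Then
\[
 b_n-b_{n-1}=\frac{\Har_n}n-\sum_{\substack{1\le y\le x\\x+y=n}}\frac1{xy}
 =\frac{(-1)^{n-1}}{n^2}.
\]
Hence $b_n=\pi^2/12+O(n^{-2})$.
\end{proof}

\section{Open problems}

The error term in Theorem~\ref{main} is expected to have order $n^{-3/2}$
\cite{PR,LPS}.  We have proved only that it is $o(1/n)$, and the exponents
in \sref{slice} are far too small to reach the expected order.

We have treated exponential weights only.  For other distributions the
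replica method predicts an additional term of order $1/n$, which depends on
the derivative of the density at~$0$.  A proof would have to combine
Theorem~\ref{stable} with convergence of the second moment of the weight of
a typical edge in the optimal matching.

Theorem~\ref{partial} concerns the mean of the integrality gap.  The form
of $\kappa$ suggests that $n$ times the gap converges in distribution to a
sum of independent contributions from the odd cycles of the fractional
optimum.  Our argument follows expectations through graphs of different
sizes, and does not establish this.

\end{document}
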